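\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,hyperref,a4wide}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\RR{\mathbb{R}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\PP{\mathbb{P}}
\newcommand\TT{\mathbb{T}}
\newcommand\EE{\mathbb{E}}
\newcommand\OO{\mathcal{O}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cN{\mathcal{N}}
\newcommand\n{\mathfrak{n}}
\newcommand\ppp{\mathfrak{p}}
\newcommand\aaa{\mathfrak{a}}
\newcommand\ddd{\mathfrak{d}}
\newcommand\M{\mathfrak{M}}
\newcommand\m{\mathfrak{m}}
\newcommand\N{\mathfrak{N}}
\newcommand\xx{\mathbf{x}}
\newcommand\yy{\mathbf{y}}
\newcommand\zz{\mathbf{z}}
\newcommand\hh{\mathbf{h}}
\newcommand\dd{\,\mathrm{d}}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
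\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\setcounter{tocdepth}{1}

\title[Equations of low degree]{Forms of differing degrees over number fields:\\ the cost of an equation of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the integral zeros, in expanding boxes, of a system of polynomials of degrees between $2$ and $D$ over a number field. The Hardy--Littlewood formula is shown to hold once the codimension of the singular loci exceeds a sum with one term per equation. This term is $D2^D$ for an equation of degree $D$, and at most $\min\{8D^d,6d2^D\}$ for an equation of degree $d<D$. In the theorems of Browning and Heath-Brown and of Frei and Madritsch, even a quadratic equation costs exponentially many variables in $D$, and the total grows quadratically with the number of equations.

The Hasse principle, weak approximation and the Manin--Peyre conjecture follow for smooth complete intersections in the corresponding range. The proof rests on a Weyl inequality on the variety cut out by the equations of lower degree, which loses no power of the size of the box.
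\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}
Throughout, $K$ is a number field, $n=[K:\QQ]$, $\OO$ is its ring of integers and $V=K\otimes_\QQ\RR$. For $2\le d\le D$, let $G_d=(G_{d,1},\ldots,G_{d,t_d})$ be a tuple of $t_d\ge0$ polynomials of degree $d$ in $\OO[x_1,\ldots,x_s]$, where $t_D\geq1$. Let $F_d$ be the tuple of their leading forms. We write $G$ and $F$ for the complete systems, and put
\[
\Delta:=\{d: t_d\ge1\},\qquad T:=\sum_d t_d,\qquad \cD_d:=\sum_{e\le d}et_e,\qquad \cD:=\cD_D .
\]
Linear equations are left out. They can be eliminated in the geometric applications, and they may confine all zeros to a face of the box in which we count.

Fix a nonzero ideal $\n\subseteq\OO$ and a bounded box $\cB\subset V^s$ whose sides are parallel to the axes given by a $\ZZ$-basis of $\n$. Our object of study is
\[
N(P):=\#\{\xx\in\n^s\cap P\cB: G(\xx)=0\}.
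\]
For $d\in\Delta$, let $B_d$ be the dimension of the affine variety $S_d$ on which the Jacobian matrix of $F_d$ has rank less than $t_d$. Set
\[
\sigma:=s-\max_{d\in\Delta}B_d .
\]

For equal degrees, $N(P)$ was evaluated asymptotically by Birch \cite{Bir} over $\QQ$ and by Skinner \cite{Ski} over $K$. Differing degrees were treated by Schmidt \cite{Sch} and by Browning and Heath-Brown \cite{BHB} over $\QQ$, and then by Frei and Madritsch \cite[Theorem 1.1]{FM} over $K$. The last two papers use the same system of hypotheses. One of these hypotheses forces
\begin{equation}\label{eq:old}
s-B_D>(\cD_{D-1}+t_D+1)\,t_D(D-1)2^{D-1}.
\end{equation}
Thus every equation, however small its degree, is charged the factor $2^D$ that comes from differencing the forms of degree $D$. We show that this can be avoided. For $2\le d<D$, let
\[
c(d,D):=8d\binom Dd+4d\sum_{j=0}^{d-1}\binom{D-1}{j}.
\]

\begin{theorem}\label{thm:main}
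Suppose that
\begin{equation}\label{eq:hyp}
\sigma>D2^Dt_D+\sum_{d=2}^{D-1}c(d,D)\,t_d .
\end{equation}
Then the singular series $\mathfrak S$ and the singular integral $\mathfrak J$, defined in \eqref{eq:SJ}, converge absolutely, and for some $\delta>0$ we have
\[
N(P)=\mathfrak S\mathfrak J\,P^{n(s-\cD)}+O\bigl(P^{n(s-\cD)-\delta}\bigr)\qquad(P\to\infty).
\]
Here $\delta$ and the implied constant depend at most on $K$, $G$, $\n$ and $\cB$.
\end{theorem}

The point of the theorem is the size of $c(d,D)$. We have
\begin{equation}\label{eq:c}
c(2,D)=8D^2,\qquad c(d,D)\le\min\{8D^d,\ 6d2^D\}.
\end{equation}
Hence an equation of fixed degree costs only polynomially many variables in $D$, whatever the number of equations. Each equation of degree at most $(\frac12-\eta)D$, with $\eta>0$ fixed, costs exponentially fewer than $2^D$. It also follows from \eqref{eq:c} that the right-hand side of \eqref{eq:hyp} is at most that of \eqref{eq:old} for all systems with $T\ge2$ and $D\ge14$. The theorem of \cite{FM} can still be the stronger one for a single form, for a few forms of small degree, or when the $B_d$ differ greatly.

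The closest recent work is that of Yeon \cite{Yeo}. For two forms over $\QQ$, of degrees $d$ and $D\ge5d$, it obtains the asymptotic formula when $\sigma>3(D-1)2^{D-1}+(d-1)2^d$. For two forms, \eqref{eq:hyp} asks for $\sigma>(1+o(1))D2^D$ in the whole range $d\le(\frac12-\eta)D$.

Conditions that are linear in the number of equations are due to Rydin Myerson \cite{RM1,RM2,RM3}. He has the coefficient $D2^D$ for forms of equal degree over $\QQ$, provided that $D\le3$ or the system is generic. It is reported in \cite{Yeo} that he has also improved on \cite{BHB}, by ``$p$-adic repulsion'', when the number of equations is large in terms of $D$. We have not seen that work, and we claim no priority for linearity in $T$ as such. Over $\QQ$, better bounds than ours are known for a single form \cite{DW} and for smooth systems consisting only of quadrics \cite{KY}.

\subsection{Consequences}
A smooth complete intersection can be defined by a system of forms with $B_d\le T-1$ for all $d\in\Delta$, see \cite[Section 3]{BHB} and \cite[Section 1.2]{FM}. Suppose that the asymptotic formula holds for all $\n$, all $\cB$ and all polynomials with these leading forms. As explained in \cite[Section 1.2]{FM}, the Hasse principle and weak approximation then follow as in \cite{Ski}, and the Manin--Peyre conjecture follows from the proof of \cite[Theorem 4.8]{Lou}. This gives the next result.

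\begin{theorem}\label{thm:ci}
Let $X\subset\PP^{s-1}_K$ be a smooth complete intersection of $T$ hypersurfaces, of which $t_d$ have degree $d$ for $2\le d\le D$. If
\[
s\ge T+D2^Dt_D+\sum_{d=2}^{D-1}c(d,D)\,t_d,
\]
then $X$ satisfies the Hasse principle, weak approximation, and the Manin--Peyre conjecture for the anticanonical heights of \cite[Section 1.2]{FM}.
\end{theorem}

\begin{corollary}
These conclusions hold for a smooth complete intersection of $r$ quadrics and one hypersurface of degree $D\ge3$ as soon as $s>D2^D+(8D^2+1)r$.
\end{corollary}

In this situation \eqref{eq:old} requires $s>(r+1)(D-1)2^D$. For $D=20$ and $r=1000$, the number of variables drops from more than $1.9\cdot10^{10}$ to less than $2.5\cdot10^7$.

\subsection{The circle method over number fields}
Let $\ddd$ be the different of $K$. Put $\Phi(x):=\exp(2\pi i\Tr x)$ for $x\in V$, and $\TT:=V/\ddd^{-1}$. For frequencies we use the Haar measure on $V$ that gives $\TT$ volume $1$. We write $|x|$ for the largest absolute value of a conjugate of $x\in V$, and take the maximum over the coordinates for vectors. Orthogonality gives
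\[
N(P)=\int_{\TT^T}S(\alpha)\dd\alpha,\qquad S(\alpha):=\sum_{\xx\in\n^s\cap P\cB}\Phi\Bigl(\sum_{d\in\Delta}\alpha_d\cdot G_d(\xx)\Bigr).
\]
We shall choose small constants $\varpi_d>0$ that decrease with $d\in\Delta$. Let $\M_d\subset\TT^{t_d}$ consist of all points $\gamma+\theta$, where $\gamma$ has finite order at most $P^{\varpi_d}$ and $|\theta|\le P^{\varpi_d-d}$. Let $\m_d$ be its complement. The major arcs are $\M:=\prod_d\M_d$, and the minor arcs are $\m:=\TT^T\smallsetminus\M$.

For $\gamma\in(K/\ddd^{-1})^T$ of order $q$, and for $\theta\in V^T$, let
\[
\Sigma(\gamma):=q^{-ns}\sum_{\xx\in(\n/q\n)^s}\Phi(\gamma\cdot G(\xx)),\qquad
\mathcal J(\theta):=\int_\cB\Phi(\theta\cdot F(\xx))\dd\xx,
\]
where $\mathrm d\xx$ gives $\n^s$ covolume $1$. Then
\begin{equation}\label{eq:SJ}
\mathfrak S:=\sum_{\gamma\in(K/\ddd^{-1})^T}\Sigma(\gamma),\qquad \mathfrak J:=\int_{V^T}\mathcal J(\theta)\dd\theta .
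\end{equation}
Given absolute convergence, $\mathfrak S\mathfrak J$ is the usual product of local densities.

To treat $\m_d$, we first integrate over the frequencies of lower degree. This leaves an exponential sum over the zeros of $G_2,\ldots,G_{d-1}$, which we difference without giving up these equations. The idea of doing so, and of recording the multilinear equations satisfied by the differences, appears for two forms in \cite{Yeo}. Over finite fields, bias relative to a variety was studied by Lampert and Ziegler \cite{LZ}.

With many equations, our argument cannot afford to lose any fixed power of $P$. In Section \ref{sec:sums} we show that multilinear sums over multilinear varieties can be moved to a smaller scale without loss, and we deduce sharp bounds for their small moments. In Section \ref{sec:iter} these moments are used to absorb each equation into the phase at the moment when the two have the same degree. Section \ref{sec:minor} completes the minor arcs. The local estimates of \cite{FM} need more variables than we have, so they are replaced in Sections \ref{sec:series} and \ref{sec:integral}.

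\subsection{Further notation}
We assume \eqref{eq:hyp} from now on. Statements involving $\epsilon$ hold for all $\epsilon>0$. Implied constants may depend on $\epsilon$, on the $\varpi_d$ and on the data of Theorem \ref{thm:main}. For $e\in\Delta$, put
\[
\Gamma:=\sum_{d<D}dt_d\binom Dd,\qquad \sigma_1:=\sigma-4\Gamma,\qquad\sigma_2:=\sigma-8\Gamma,\qquad
\vartheta_e:=\frac{2et_e}{\sigma_1},\qquad\lambda_e:=\frac{4et_e}{\sigma_2}.
\]
Since $\sum_{j<d}\binom{D-1}j\ge2^{d-1}$, our hypothesis gives, for every $d\in\Delta$,
\begin{equation}\label{eq:budget}
2^{d-1}\vartheta_d+\sum_{\substack{e\in\Delta\\ e<d}}\lambda_e\sum_{j<e}\binom{d-1}j<1
\qquad\text{and}\qquad 0<\vartheta_d<\lambda_d<1 .
\end{equation}

For $\xx\in V^s$ let $\rho(\xx):=\exp(-\pi\sum_{i,\tau}|\tau x_i|^2)$, where $\tau$ runs over the complex embeddings of $K$. Then
\begin{equation}\label{eq:gauss}
\rho\Bigl(\frac{\yy}X\Bigr)\rho\Bigl(\frac{\yy+\zz}X\Bigr)=\rho\Bigl(\frac{\zz}{\sqrt2X}\Bigr)\rho\Bigl(\frac{\yy+\zz/2}{X/\sqrt2}\Bigr).
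\end{equation}
We write $\partial_\hh f(\xx):=f(\xx+\hh)-f(\xx)$. The polar forms of $F_e$ are $F_e(\yy_1|\cdots|\yy_e):=\partial_{\yy_1}\cdots\partial_{\yy_e}F_e$.

We shall work with at most $2D$ vectors $\yy_u\in\OO^s$. Their indices $u$ are called \emph{vertices}, and each vertex carries a \emph{scale} $X_u>0$. An \emph{edge} is a set $I$ of vertices with $|I|\in\Delta$. For an edge $I=\{u_1,\ldots,u_e\}$ we put $t_I:=t_e$ and
\[
M_I:=F_e(\yy_{u_1}|\cdots|\yy_{u_e})\in\OO^{t_I}.
\]
Let $\mu_I$ be the Haar measure on $\TT^{t_I}$ of total mass $\prod_{u\in I}X_u^{nt_I}$, and let
\begin{equation}\label{eq:w}
w_I:=\int\Phi(\gamma\cdot M_I)\dd\mu_I(\gamma)=\mathbf 1_{M_I=0}\prod_{u\in I}X_u^{nt_I}.
\end{equation}
For a family $\cE$ of edges we write $w_\cE:=\prod_{I\in\cE}w_I$ and $r_u:=\sum_{u\in I\in\cE}t_I$. The \emph{weight} of $\cE$ is $\sum_ur_u=\sum_{I\in\cE}|I|t_I$. A family of edges that are all properly contained in one edge has weight at most $\Gamma$.

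Given a set $U$ of vertices and a $V$-valued function $\phi$, we define
\[
\EE_U\,g:=\sum_{(\yy_u)_{u\in U}}g\prod_{u\in U}X_u^{-ns}\rho(\yy_u/X_u),\qquad
\beta_\cE(\hh;\phi):=\EE_U\,w_\cE\,\Phi(\phi).
\]
Here $\hh$ denotes the fixed values of the vectors at the vertices outside $U$. It is omitted if there are none.

\subsection{The additive bound}
One would like each equation to cost only what it costs on its own, so that $\sigma>C\sum_dd2^dt_d$ suffices with an absolute constant $C$. Theorem \ref{thm:main} gives this, with $C=2$, whenever $\sum_{d<D}c(d,D)t_d\le D2^Dt_D$. We do not prove it in general. A heuristic count suggests that differencing cannot do so. The $D-1$ differences taken inside an intersection of $r$ quadrics satisfy $r\binom{D-1}2$ equations in $(D-1)s$ unknowns, so one expects to need $s\gg rD$. Our bound exceeds this by a factor $O(D)$.

\section{Exponential sums}\label{sec:sums}

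The positivity of Gaussian sums over lattices underlies everything in this section.

\begin{lemma}\label{lem:theta}
Let $\Lambda\subseteq\OO^s$ be an $\OO$-submodule of rank $k$. For $X>0$ and $\xi\in V^s$, put $Z(X,\xi):=\sum_{\yy\in\Lambda}\rho(\yy/X)\Phi(\xi\cdot\yy)$. Then $Z(X,\xi)\ge0$, and the following hold.
\begin{enumerate}
\item For all $\xx_0,\yy_0\in V^s$, we have $\bigl|\sum_{\yy\in\yy_0+\Lambda}\rho((\yy-\xx_0)/X)\Phi(\xi\cdot\yy)\bigr|\le Z(X,\xi)$.
\item If $a\in\OO$ and $0<|a|\le H$, then $Z(X,\xi)\le H^{nk}Z(X/H,a\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Poisson summation in the real span $W$ of $\Lambda$. It expresses $Z$ as a sum of positive terms over the dual lattice, divided by the covolume of $\Lambda$. A translation of the Gaussian along $W$ multiplies these terms by numbers of modulus $1$. A translation orthogonal to $W$ multiplies them by a number in $(0,1]$. This proves (1).

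Passing to $a\Lambda$ enlarges the dual lattice and multiplies the covolume by $|N(a)|^k$. Hence
\[
Z(X,\xi)\le|N(a)|^k\sum_{\yy\in\Lambda}\rho(a\yy/X)\Phi(a\xi\cdot\yy).
\]
The quadratic form defining $\rho(a\yy/X)$ is at most the one defining $\rho(H\yy/X)$. Therefore the quotient of their Fourier transforms on $W$ is largest at the origin, where it equals $H^{nk}|N(a)|^{-k}$. Another Poisson summation gives (2).
\end{proof}

Part (1) is used as follows. Consider a sum over several vectors, weighted by translated Gaussians, restricted by some equations and twisted by $\Phi(\phi)$. Suppose that $\phi$ and the equations are affine in $\yy_u$. When the other vectors are fixed, $\yy_u$ runs over a coset of a module or over the empty set. So the absolute value of the sum is at most the non-negative sum obtained by the following three changes:
\begin{itemize}
\item the Gaussian in $\yy_u$ is centred at the origin;
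\item $\phi$ is replaced by its part that is linear in $\yy_u$;
\item each equation involving $\yy_u$ is replaced by its part that is linear in $\yy_u$.
\end{itemize}
We call this \emph{linearising in $\yy_u$}. In particular, $\beta_\cE(\hh;\phi)\ge0$ if $\phi$ is linear in $\yy_u$ for some $u\in U$.

The next lemma is a relative form of Lovett's subadditivity of analytic rank \cite{Lov}.

\begin{lemma}\label{lem:double}
Let $U$ be ordered, and let $\cE$ be a family of edges that meet $U$. Introduce a new vertex $u'$ for each $u\in U$. For $I\in\cE$, form $I'$ by replacing the largest element $u$ of $I\cap U$ by $u'$, and let $\cE':=\{I':I\in\cE\}$. If $\phi$ and $\psi$ are multilinear in $(\yy_u)_{u\in U}$, then
\[
\beta_\cE(\hh;\phi)\,\beta_\cE(\hh;\phi+\psi)\ll\beta_{\cE\cup\cE'}(\hh;\psi).
\]
On the right we sum over the vectors at all $u$ and $u'$, with scales $X_u/\sqrt2$ and $\sqrt2X_u$ respectively.
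\end{lemma}

\begin{proof}
The first factor is real, so we may conjugate it. Call its variables $\yy_u$, call those of the second factor $\yy_u+\zz_u$, and apply \eqref{eq:gauss}. The phase is $(\phi+\psi)(\yy+\zz)-\phi(\yy)$, and the equations are
\[
M_I(\hh,\yy)=0,\qquad M_I(\hh,\yy+\zz)-M_I(\hh,\yy)=0\qquad(I\in\cE).
\]
Fix $\zz$ and linearise in the $\yy_u$ in increasing order. The phase becomes $\psi(\yy)$, and the first equation does not change. Let $I\cap U=\{u_1<\cdots<u_l\}$. After the steps $u_1,\ldots,u_{l-1}$, a single term of the second equation is left, namely $M_I(\hh,\yy_{u_1},\ldots,\yy_{u_{l-1}},\zz_{u_l})$. It does not involve $\yy_{u_l}$, so it survives. It equals $M_{I'}$ if we put $\yy_{u'}:=\zz_u$.
\end{proof}

\begin{lemma}\label{lem:geom}
\begin{enumerate}
\item Let $k$ be an algebraic closure of $K$, or of $\OO/\ppp$ with $\ppp$ outside a finite set. Let $e\in\Delta$ and $c\in k^{t_e}\smallsetminus\{0\}$. The tuples $(\yy_1,\ldots,\yy_{e-1})$ for which the linear form $c\cdot F_e(\yy_1|\cdots|\yy_{e-1}|\,\cdot\,)$ vanishes form a variety of codimension at least $\sigma$.
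\item Let $\cE$ be a family of edges and $u$ a vertex. Regard the components of the $M_I$ with $u\in I\in\cE$ as $r_u$ linear forms in $\yy_u$. The values of the other vectors for which these forms are linearly dependent form a variety over $K$ of codimension at least $\sigma-r_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
The variety in (1) is a cone. Its intersection with the diagonal, a linear space of dimension $s$, lies in $S_e$. For all but finitely many $\ppp$, the residue characteristic exceeds $D$ and the reduction of $S_e$ has dimension $B_e\le s-\sigma$. So (1) follows from the affine dimension theorem.

For (2), it suffices to show that each fixed nontrivial relation $\sum_Ic_I\cdot M_I=0$ holds only in codimension at least $\sigma$. Choose $I$ maximal with $c_I\ne0$, and fix the vectors outside $I$. The relation amounts to $s$ equations in the vectors indexed by $I\smallsetminus\{u\}$. Their parts of degree $|I|-1$ define the cone in (1), and all other terms have lower degree. Intersecting with the hyperplane at infinity shows that the solution set has dimension at most that of this cone.
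\end{proof}

In the next three lemmas, $J$ is an edge, $e:=|J|$, $t:=t_e$, and $\cE$ is a family of edges properly contained in $J$. We take $U=J$ and give all vertices the same scale $X\ge1$. We abbreviate
\begin{equation}\label{eq:beta}
\beta(\alpha;X):=\beta_\cE(\alpha\cdot M_J),\qquad\beta^0(\alpha;X):=\beta_\emptyset(\alpha\cdot M_J)\qquad(\alpha\in\TT^t).
\end{equation}
A \emph{prime of size $H$} is a prime element $p\in\OO$ with $H\ll|\tau p|\le H$ for all embeddings $\tau$. One exists for every large $H$, by the prime ideal theorem for the principal class and the unit theorem.

\begin{lemma}\label{lem:torsion}
Let $H$ be large and $p$ a prime of size $H$. Suppose that $b\in\TT^t$ has annihilator $p^m\OO$, where $m\ge1$ and $H^{m+e-1}\le(2X)^e$. Then $\beta^0(b;X)\ll H^{-n\sigma}$.
\end{lemma}

\begin{proof}
Identify $\OO^s$ with $\ZZ^N$, $N=ns$, by means of a basis $\mathbf e_1,\ldots,\mathbf e_N$. Put $L_i:=\Tr(b\cdot F_e(\yy_1|\cdots|\yy_{e-1}|\mathbf e_i))$. Let $\cN(Y,\eta)$ count the tuples $(\yy_1,\ldots,\yy_{e-1})$ whose coordinates are less than $Y$ in absolute value and for which all $\|L_i\|<\eta$. Here $\|\cdot\|$ is the distance to $\ZZ$. Poisson summation in $\yy_e$ gives, for some $c_1>0$,
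\[
\beta^0(b;X)\ll X^{-N(e-1)}\sum_{A=1}^\infty\exp(-c_1A^2)\,\cN(AX,A/X).
\]
The box principle, applied to each $\yy_j$ in turn, shows that $\cN(AX,A/X)\ll A^{O(1)}\cN(X,1/X)$.

We recall Davenport's shrinking lemma \cite[Lemma 12.6]{Dav}. Take $N$ real linear forms in $N$ variables with symmetric matrix, and $a>1$. Let $\nu(Z)$ count the integer vectors of size less than $aZ$ at which all the forms are within $Z/a$ of an integer. Then $\nu(Z_2)\ll(Z_2/Z_1)^N\nu(Z_1)$ for $0<Z_1\le Z_2\le1$. Applying this to each $\yy_j$ in turn, we obtain
\[
\beta^0(b;X)\ll Y^{-N(e-1)}\cN(Y,Y^{e-1}X^{-e}),\qquad Y:=c_2H,
\]
where $c_2>0$ is a small constant.

Take a tuple counted on the right, and let $z\in p^{-m}\ddd^{-1}$ be a coefficient of the linear form $b\cdot F_e(\yy_1|\cdots|\yy_{e-1}|\,\cdot\,)$. There is $z_0\in\ddd^{-1}$ with $|z-z_0|\ll c_2H^{-m}$. Then $p^m(z-z_0)$ is an element of $\ddd^{-1}$ of size $O(c_2)$, so $z=z_0$. Now $p^{m-1}b$ is a nonzero element of $(p^{-1}\ddd^{-1}/\ddd^{-1})^t\cong(\OO/p)^t$. Hence the tuple reduces modulo $p$ to a point on a variety as in Lemma \ref{lem:geom}(1). That variety has bounded degree, so it has $O(|N(p)|^{s(e-1)-\sigma})$ points over $\OO/p$. Each of them comes from $O(1)$ tuples, and the lemma follows.
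\end{proof}

We can remove the equations indexed by $\cE$ at the price of a power of the scale. The next lemma allows us to make the scale small before doing so. Dilations play a related role in the van der Corput argument of \cite{DW}.

\begin{lemma}\label{lem:dilate}
We have $\beta(\alpha;X)\le X^{n\Gamma}\beta^0(\alpha;X)$. Moreover, suppose that $X\ge H^2$ and that $a$ is a product of $e$ elements $a_u\in\OO$ with $0<|a_u|\le H$. Then
\[
\beta(\alpha;X)\le\beta(a\alpha;X/H)+O\bigl(H^{-n\sigma_1/2}\bigr).
\]
\end{lemma}

\begin{proof}
For the first bound, expand $w_\cE$ by \eqref{eq:w} and linearise in all the vectors. This removes every term $\gamma_I\cdot M_I$ from the phase.

For the second bound, we change the scales from $X$ to $X/H$ one vertex at a time. At the vertex $u$, fix the other vectors. Then $\yy_u$ runs over the module defined by the $r_u$ linear forms of Lemma \ref{lem:geom}(2), and $X_u$ enters the normalisation through the factor $X_u^{n(r_u-s)}$.

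If the forms are independent, the module has rank $s-r_u$. By Lemma \ref{lem:theta}(2), the normalised sum over $\yy_u$ does not decrease when $(X_u,\alpha)$ is replaced by $(X_u/H,a_u\alpha)$. The new sums over $\yy_u$ are non-negative for all values of the other vectors. So it only remains to bound the original contribution of those values for which the forms are dependent.

A fixed variety of dimension $k$ has $O(R^k)$ points in any product of sets with at most $R$ elements each. We apply this to cubes of side $X/H$, and estimate the sum over $\yy_u$ trivially. By Lemma \ref{lem:geom}(2), and since $X\le(X/H)^2$, the contribution is
\[
\ll X^{n\Gamma}(X/H)^{-n(\sigma-r_u)}\le(X/H)^{-n(\sigma-3\Gamma)}\le H^{-n\sigma_1/2}.\qedhere
\]
\end{proof}

The proof of part (2) below is a repulsion argument in the sense of Rydin Myerson \cite{RM1}, carried out at a finite prime.

\begin{lemma}\label{lem:moment}
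\begin{enumerate}
\item We have $\beta(\alpha;X)\ll X^\epsilon$.
\item We have $\int\beta(\alpha;X)^{\vartheta_e}\dd\mu_J(\alpha)\ll X^\epsilon$.
\item For each $\varpi\in(0,1]$ there is $\delta>0$ with the following property. If $X$ is large and $\beta(\alpha;X)\ge X^{-\delta}$, then $\alpha$ lies within $X^{\varpi-e}$ of a point of order at most $X^\varpi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $X$ is large. Let $X^\epsilon\le H\le X$, and choose the integer $l\ge0$ for which $X':=X/H^l$ lies in $[H,H^2)$. Then $l\le1/\epsilon$. Let $p$ be a prime of size $H$. We apply Lemma \ref{lem:dilate} $l$ times, with all $a_u\in\{1,p\}$, and find that
\begin{equation}\label{eq:down}
\beta(\alpha;X)\le H^{2n\Gamma}\beta^0(p^i\alpha;X')+O\bigl(H^{-n\sigma_1/2}\bigr)\qquad(0\le i\le el).
\end{equation}
Since $\beta^0\ll1$, the choice $H=X^\epsilon$ gives (1).

For (2), let $m\ge1$ be maximal with $H^{m+e-1}\le X^e$. Let $\mathcal G\subset\TT^t$ be the group of points killed by $p^m$. As $m\le e/\epsilon$, we have $\#\mathcal G\gg H^{nmt}\ge(X/H)^{net}$.

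Let $b\in\mathcal G$ have annihilator $p^{m_0}\OO$ with $m_0\ge1$, and put $i:=\min\{m_0-1,el\}$. Then $p^ib$ has annihilator $p^{m_1}\OO$, where $m_1:=m_0-i\ge1$ and $H^{m_1+e-1}\le X'^e$. Lemma \ref{lem:double} for the empty family and Lemma \ref{lem:torsion} give
\[
\beta^0(p^i\alpha;X')\,\beta^0(p^i(\alpha+b);X')\ll\beta^0(p^ib;X'/\sqrt2)\ll H^{-n\sigma}.
\]
By \eqref{eq:down}, there is thus a constant $C$ with
\[
\min\{\beta(\alpha;X),\beta(\alpha+b;X)\}\le CH^{-n\sigma_1/2}\qquad(\alpha\in\TT^t,\ b\in\mathcal G\smallsetminus\{0\}).
\]
So the set on which $\beta(\alpha;X)>CH^{-n\sigma_1/2}$ has pairwise disjoint translates under $\mathcal G$. Its $\mu_J$-measure is therefore $O(H^{net})$.

Note that $(H^{-n\sigma_1/2})^{\vartheta_e}=H^{-net}$. Hence each dyadic range of $H$ between $X^\epsilon$ and $X$ contributes $O(1)$ to the integral. The values below the level $H=X$ also contribute $O(1)$, because $\mu_J$ has mass $X^{net}$. The values above the level $H=X^\epsilon$ contribute $X^{O(\epsilon)}$, by (1). This proves (2).

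For (3), take $H:=X^{\varpi/(2e)}$ and $Y:=X/H$. If $\delta$ is small, Lemma \ref{lem:dilate} gives $\beta(k\alpha;Y)\ge X^{-\delta}/2$ for all integers $1\le k\le H$. The function $\beta(\,\cdot\,;Y)$ has Lipschitz constant $\ll Y^e\beta(0;2Y)\ll Y^eX^\delta$. So it is at least $X^{-\delta}/4$ on the balls of radius $Y^{-e}X^{-3\delta}$ around the points $k\alpha$. By (1) and (2), its integral against $\mu_J$, taken at the scale $Y$, is $O(X^\delta)$. If the balls were disjoint, we would get $H\ll X^{(3nt+2)\delta}$, which is false for small $\delta$. Hence some $k\alpha$ with $1\le k\le H$ lies within $2Y^{-e}\le X^{\varpi-e}$ of $0$. This proves (3).
\end{proof}

Finally, we allow edges that are not contained in $J$.

\begin{lemma}\label{lem:outer}
Suppose that all scales are $\asymp P$. Let $\cE$ be a family of edges of weight at most $2\Gamma$, and let $J$ be an edge contained in no member of $\cE$. Then
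\[
\int\beta_\cE(\alpha\cdot M_J)^{\lambda_{|J|}/2}\dd\mu_J(\alpha)\ll P^\epsilon .
\]
\end{lemma}

\begin{proof}
Let $X$ be the least scale. For an edge $I$, let $b_I(\alpha)$ be the function $\beta(\alpha;X)$ of \eqref{eq:beta}, formed with $I$ and the members of $\cE$ properly contained in $I$. Put $\Theta(\cE):=\sum_{I\in\cE}\vartheta_{|I|}$. Then $1-\Theta(\cE)\ge1-4\Gamma/\sigma_1=\sigma_2/\sigma_1$. We claim that
\begin{equation}\label{eq:claim}
\beta_\cE(\alpha\cdot M_J)\ll P^\epsilon\,b_J(\alpha)^{1-\Theta(\cE)}.
\end{equation}
Since $(\lambda_{|J|}/2)(\sigma_2/\sigma_1)=\vartheta_{|J|}$, the lemma follows from this and Lemma \ref{lem:moment}(1) and (2).

We prove \eqref{eq:claim} for all admissible $J$ by induction on $\#\cE$. Suppose first that all members of $\cE$ lie in $J$. The vectors outside $J$ then contribute a bounded factor. Lemma \ref{lem:theta}(2) with $a=1$ gives $\beta_\cE(\alpha\cdot M_J)\ll b_J(\alpha)$, which suffices by Lemma \ref{lem:moment}(1).

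Otherwise, choose a maximal member $I$ of $\cE$ that is not contained in $J$, and let $\cE_1:=\cE\smallsetminus\{I\}$. By \eqref{eq:w},
\[
\beta_\cE(\alpha\cdot M_J)=\int\beta_{\cE_1}(\alpha\cdot M_J+\gamma\cdot M_I)\dd\mu_I(\gamma).
\]
Neither of $I$ and $J$ contains the other. So linearising in the vectors of $J$ removes $\gamma\cdot M_I$ from the phase, and linearising in those of $I$ removes $\alpha\cdot M_J$. The induction hypothesis applies to both $(\cE_1,J)$ and $(\cE_1,I)$. Hence the integrand is
\[
\ll P^\epsilon\min\{b_J(\alpha),b_I(\gamma)\}^{1-\Theta(\cE_1)}\le P^\epsilon\,b_J(\alpha)^{1-\Theta(\cE)}\,b_I(\gamma)^{\vartheta_{|I|}}.
\]
Lemma \ref{lem:moment}(2) completes the induction.
\end{proof}

\section{The iterative argument}\label{sec:iter}

Fix $d\in\Delta$. In this section we estimate the sum
\[
W_d(\alpha,\xi):=P^{n(\cD_{d-1}-s)}\sum_{\substack{\xx\in\OO^s\\ G_e(\xx)=0\text{ for all }e<d}}\rho(\xx/P)\,\Phi(\alpha\cdot G_d(\xx)+\xi\cdot\xx),
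\]
where $\alpha\in\TT^{t_d}$ and $\xi\in\TT^s$. Write $[j]:=\{1,\ldots,j\}$ and $P_j:=2^{-j/2}P$. Let $\cH$ be the family of all edges properly contained in $[d]$.

\begin{lemma}\label{lem:weyl}
Form $\beta(\alpha;X)$ as in \eqref{eq:beta}, with $J=[d]$ and $\cE=\cH$. There is a constant $a>\vartheta_d$ such that, uniformly in $\alpha$ and $\xi$,
\[
W_d(\alpha,\xi)\ll P^\epsilon\beta(\alpha;P_{d-1})^a .
\]
\end{lemma}

We give the vertices the scales $X_j:=\sqrt2P_{j-1}$ for $j<d$, and $X_d:=P_{d-1}$. After $j$ differencing steps, where $0\le j<d$, the vectors at the vertices in $[j]$ have fixed values $\hh=(\hh_1,\ldots,\hh_j)$. The sums $\beta_\cE(\hh;\phi)$ then run over $U_j:=[d]\smallsetminus[j]$. Let
\begin{align*}
\cC_j&:=\{I\in\cH:I\subseteq[j]\},\\
\cH_j&:=\{I\in\cH:\emptyset\ne I\cap U_j\ne U_j\},\\
\cA_j&:=\{I\in\cH:U_j\subseteq I,\ j\notin I\}\qquad(j\ge1).
\end{align*}
Then $\cH_0=\cH$ and $\cH_{d-1}=\emptyset$. For $1\le j<d$ we have
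\begin{equation}\label{eq:split}
\cH_{j-1}=(\cC_j\smallsetminus\cC_{j-1})\sqcup\cH_j\sqcup\cA_j .
\end{equation}
A function $\Omega\ge1$ of $(\hh_1,\ldots,\hh_j)$, which may depend on $P$, is called \emph{tame} if $\EE_{[j]}w_{\cC_j}\Omega\ll P^\epsilon$. The constant $1$ is tame, by Lemma \ref{lem:theta}(2) and Lemma \ref{lem:moment}(1) with $\alpha=0$. The sum of two tame functions is tame.

The next lemma measures the cost of absorbing the equations attached to one edge.

\begin{lemma}\label{lem:absorb}
Let $1\le j<d$, and let $\cE\subseteq\cH$ consist of edges that meet $U_j$. Let $J\in\cH$ contain $U_j$ and be contained in no member of $\cE$. Suppose that $\lambda:=\lambda_{|J|}<a\le1$, and put $a':=(a-\lambda)/(1-\lambda)$, so that $a-\lambda\le a'\le a$. Then there is a tame function $\Omega$ such that
\[
\int\beta_\cE(\hh;\phi+\gamma\cdot M_J)^a\dd\mu_J(\gamma)\ll\Omega(\hh)^{a-a'}\beta_{\cE\cup\{J\}}(\hh;\phi)^{a'}
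\]
for all $\hh$ and all $\phi$ that are multilinear in $(\yy_u)_{u\in U_j}$.
\end{lemma}

\begin{proof}
Put $A(\gamma):=\beta_\cE(\hh;\phi+\gamma\cdot M_J)\ge0$, and let $\gamma_0$ be a point where $A$ is largest. By Lemma \ref{lem:double},
\[
A(\gamma_0+\gamma)^2\le A(\gamma_0)A(\gamma_0+\gamma)\ll\beta_{\cE\cup\cE'}(\hh;\gamma\cdot M_J).
\]
The right-hand side does not depend on $\phi$. It follows that $\int A^\lambda\dd\mu_J\ll\Omega(\hh)^\lambda$, where
\[
\Omega(\hh):=1+\Bigl(\int\beta_{\cE\cup\cE'}(\hh;\gamma\cdot M_J)^{\lambda/2}\dd\mu_J(\gamma)\Bigr)^{2/\lambda}.
\]
By \eqref{eq:w} we also have $\int A\dd\mu_J=\beta_{\cE\cup\{J\}}(\hh;\phi)$. The required bound follows from H\"older's inequality between the exponents $\lambda$ and $1$.

It remains to show that $\Omega$ is tame. Minkowski's integral inequality with exponent $2/\lambda$ gives
\[
\EE_{[j]}w_{\cC_j}(\Omega-1)\le\Bigl(\int\beta_{\cC_j\cup\cE\cup\cE'}(\gamma\cdot M_J)^{\lambda/2}\dd\mu_J(\gamma)\Bigr)^{2/\lambda}.
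\]
The family $\cC_j\cup\cE\cup\cE'$ has weight at most $2\Gamma$, and none of its members contains $J$. So the right-hand side is $O(P^\epsilon)$, by Lemma \ref{lem:outer}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weyl}]
For $1\le i<d$, put $L_i:=\sum_{I\in\cA_i}\lambda_{|I|}$. An edge $I\in\cH$ lies in $\cA_i$ exactly when $i$ is the largest element of $[d]\smallsetminus I$. In that case, $2^{d-1-i}$ is the number of subsets of $[d-1]$ whose $d-|I|$ smallest elements form the set $[d]\smallsetminus I$. The number of subsets of $[d-1]$ with at least $d-e$ elements is $\sum_{k<e}\binom{d-1}k$. So \eqref{eq:budget} gives
\begin{equation}\label{eq:L}
\sum_{i=1}^{d-1}2^{d-1-i}L_i=\sum_{\substack{e\in\Delta\\e<d}}\lambda_e\sum_{k<e}\binom{d-1}k<1-2^{d-1}\vartheta_d .
\end{equation}

For $e\in\Delta$ with $e<d$, and for $A\subseteq[j]$, put $G_{e,A}:=(\prod_{i\in A}\partial_{\hh_i})G_e$. These polynomials have degree at most $e-|A|$. We call $(e,A)$ \emph{active at level $j$} if $1\le e-|A|<d-j$. Let $\nu_j(\xx)$ be the product of the factors $P^{net_e}\mathbf 1_{G_{e,A}(\xx)=0}$ over these pairs. For $f\in V[\xx]$ of degree at most $d-j$, let $\tilde f:=\partial_{\yy_{j+1}}\cdots\partial_{\yy_d}f$, which is multilinear, and let
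\[
\mathcal S_j(\hh;f):=\sup_{\xx_0\in V^s}\Bigl|P^{-ns}\sum_{\xx\in\OO^s}\rho\Bigl(\frac{\xx-\xx_0}{P_j}\Bigr)\nu_j(\xx)\Phi(f(\xx))\Bigr| .
\]
We show by downward induction on $j$ that there are a tame function $\Omega_j$ and a constant $a_j\in(0,1]$ such that, uniformly in $\hh$ and $f$,
\begin{equation}\label{eq:ind}
\mathcal S_j(\hh;f)\ll\Omega_j(\hh)^{1-a_j}\beta_{\cH_j}(\hh;\tilde f)^{a_j},\qquad
2^{d-1-j}a_j\ge1-\sum_{i=j+1}^{d-1}2^{d-1-i}L_i .
\end{equation}
No pair is active at level $d-1$. So for $j=d-1$ we can take $a_j=1$, by Lemma \ref{lem:theta}(1).

Assume \eqref{eq:ind} for some $j\ge1$. By \eqref{eq:L}, we have $a_j>L_j$. Write $\hh=(\hh',\hh_j)$. Let $f$ have degree at most $d-j+1$. Square the sum defining $\mathcal S_{j-1}(\hh';f)$, and call the two variables $\xx$ and $\xx+\hh_j$. Each pair $(e,A)$ active at level $j-1$ yields the two conditions $G_{e,A}(\xx)=0$ and $G_{e,A\cup\{j\}}(\xx)=0$. The resulting pairs $(e,A')$ are of three kinds.
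\begin{itemize}
\item Those with $e-|A'|=0$ give the equations $M_I=0$ for $I\in\cC_j\smallsetminus\cC_{j-1}$. These do not involve $\xx$.
\item Those with $1\le e-|A'|<d-j$ are exactly the pairs active at level $j$.
\item Those with $e-|A'|=d-j$ correspond bijectively to the edges $I=A'\cup U_j$ in $\cA_j$.
\end{itemize}
We detect the conditions of the third kind by characters. Using \eqref{eq:gauss}, we find that
\begin{equation}\label{eq:step}
\mathcal S_{j-1}(\hh';f)^2\ll\EE_{\{j\}}\,w_{\cC_j\smallsetminus\cC_{j-1}}\int\mathcal S_j\Bigl(\hh;\ \partial_{\hh_j}f+\sum_{I\in\cA_j}\gamma_I\cdot G_{|I|,I\cap[j]}\Bigr)\prod_{I\in\cA_j}\mathrm d\mu_I(\gamma_I).
\end{equation}
The new phase has degree at most $d-j$. Its multilinear form is $\tilde f+\sum_I\gamma_I\cdot M_I$, with $\yy_j=\hh_j$.

Insert \eqref{eq:ind}, and integrate over the $\gamma_I$ in order of increasing $|I|$. At each stage, $I$ is contained neither in a member of $\cH_j$ nor in an edge treated earlier. So Lemma \ref{lem:absorb} applies, and it lowers the exponent by at most $\lambda_{|I|}$. We conclude that the integral in \eqref{eq:step} is
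\[
\ll\Omega(\hh)^{1-a'}\beta_{\cH_j\cup\cA_j}(\hh;\tilde f)^{a'},\qquad 0<a_j-L_j\le a'\le1 .
\]
Here $\Omega$ is the sum of $\Omega_j$ and the functions supplied by Lemma \ref{lem:absorb}, so it is tame and independent of $f$. H\"older's inequality in $\hh_j$ and \eqref{eq:split} now give
\[
\mathcal S_{j-1}(\hh';f)^2\ll\Omega_{j-1}(\hh')^{1-a'}\beta_{\cH_{j-1}}(\hh';\tilde f)^{a'},\qquad
\Omega_{j-1}:=1+\EE_{\{j\}}w_{\cC_j\smallsetminus\cC_{j-1}}\Omega .
\]
The function $\Omega_{j-1}$ is tame. This proves \eqref{eq:ind} for $j-1$, with $a_{j-1}:=a'/2$.

At level $0$ we have $\Omega_0\ll P^\epsilon$, and \eqref{eq:L} gives $a_0>\vartheta_d$. Take $f=\alpha\cdot G_d+\xi\cdot\xx$, for which $\tilde f=\alpha\cdot M_{[d]}$. Finally, reduce all scales to $P_{d-1}$ by Lemma \ref{lem:theta}(2).
\end{proof}

\section{Minor arcs}\label{sec:minor}

\begin{lemma}\label{lem:minor1}
For each $d\in\Delta$ and $\varpi_d\in(0,1]$, there is $\delta_d>0$, independent of the other $\varpi_e$, such that
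\[
\int_{\m_d}\sup_\xi|W_d(\alpha,\xi)|\dd\alpha\ll P^{-ndt_d-\delta_d}.
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:moment}(3) with $\varpi=\varpi_d/2$ shows that $\beta(\alpha;P_{d-1})\ll P^{-\delta}$ on $\m_d$, for some $\delta>0$. By Lemma \ref{lem:weyl}, the integrand is then $\ll P^{\epsilon-\delta(a-\vartheta_d)}\beta(\alpha;P_{d-1})^{\vartheta_d}$. Now apply Lemma \ref{lem:moment}(2), noting that $\mu_{[d]}$ has mass $\asymp P^{ndt_d}$.
\end{proof}

\begin{lemma}\label{lem:minor2}
Let $\varpi_{\min\Delta}\in(0,1]$ be given. The remaining $\varpi_d$ can be chosen so that, for some $\delta>0$,
\[
\int_\m S(\alpha)\dd\alpha\ll P^{n(s-\cD)-\delta}.
\]
\end{lemma}

\begin{proof}
The set $\m$ is the disjoint union, over $d\in\Delta$, of the sets
\[
\m^{(d)}:=\prod_{e<d}\TT^{t_e}\times\m_d\times\prod_{e>d}\M_e .
\]
Fix $d$. Let $Y:=\max_{e>d}P^{\varpi_e}$, with $Y:=1$ if $d=D$. In this proof, the exponents written $O(1)$ do not depend on the $\varpi_e$. For $e>d$, write $\alpha_e=\gamma_e+\theta_e$ as in the definition of $\M_e$. Consider the function
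\[
g(\xx):=\mathbf 1_{\n^s\cap P\cB}(\xx)\,\rho(\xx/P)^{-1}\,\Phi\Bigl(\sum_{e>d}\alpha_e\cdot G_e(\xx)\Bigr)\qquad(\xx\in\OO^s).
\]
It is a product of three functions, each of which is the Fourier transform of a measure on $\TT^s$.
\begin{itemize}
\item The first is $\mathbf 1_{\n^s\cap P\cB}$. By the usual bound for the Dirichlet kernel, its measure has total variation $O((\log P)^{ns})$.
\item The second is $\Phi(\sum_{e>d}\gamma_e\cdot G_e(\xx))$. It is periodic modulo a positive integer at most $Y^D$, so the total variation is $Y^{O(1)}$.
\item The third is $\omega(\xx/P)\rho(\xx/P)^{-1}\Phi(\sum_{e>d}\theta_e\cdot G_e(\xx))$, where $\omega$ is smooth, compactly supported and equal to $1$ on $\cB$. As a function of $\xx/P$, it has $k$-th derivatives $O_k(Y^k)$. So the total variation is $O(Y^{ns+1})$.
\end{itemize}
Thus $g$ is a superposition of characters $\Phi(\xi\cdot\xx)$ with total mass $\ll P^\epsilon Y^{O(1)}$.

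Integration over the $\alpha_e$ with $e<d$ imposes the equations $G_e(\xx)=0$. It leaves a sum that is
\[
\ll P^{n(s-\cD_{d-1})+\epsilon}\,Y^{O(1)}\sup_\xi|W_d(\alpha_d,\xi)| .
\]
For $e>d$, the volume of $\M_e$ is $\ll Y^{O(1)}P^{-net_e}$. By Lemma \ref{lem:minor1},
\[
\int_{\m^{(d)}}S(\alpha)\dd\alpha\ll P^{n(s-\cD)-\delta_d+\epsilon}\,Y^{O(1)} .
\]
We choose the $\varpi_e$ in order of increasing $e$, each one small enough in terms of the $\varpi_d$ and $\delta_d$ with $d<e$.
\end{proof}

\section{Major arcs: singular series}\label{sec:series}

Let $\mathfrak S(P)$ be the part of the series $\mathfrak S$ in which each $\gamma_d$ has order at most $P^{\varpi_d}$. Let $\mathfrak J(P)$ be the part of the integral $\mathfrak J$ in which $|\theta_d|\le P^{\varpi_d}$ for each $d$.

\begin{lemma}\label{lem:major}
If $\varpi_{\min\Delta}$ is small enough, then
\[
\int_\M S(\alpha)\dd\alpha=\mathfrak S(P)\mathfrak J(P)P^{n(s-\cD)}+O\bigl(P^{n(s-\cD)-1/2}\bigr).
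\]
\end{lemma}

\begin{proof}
Put $Y:=\max_dP^{\varpi_d}$. Distinct points of order at most $Y$ are $\gg Y^{-2}$ apart. So the arcs that make up $\M_d$ are disjoint for large $P$. Let $\alpha=\gamma+\theta\in\M$, and let $q\le Y^D$ be the order of $\gamma$. Split $S(\alpha)$ into classes modulo $q\n^s$, and compare the sum over each class with an integral. On $P\cB$, the function $\theta\cdot G$ has gradient $O(Y/P)$ and differs from $\theta\cdot F$ by $O(Y/P)$. Hence
\[
S(\alpha)=P^{ns}\,\Sigma(\gamma)\,\mathcal J\bigl((P^d\theta_d)_d\bigr)+O(qYP^{ns-1}).
\]
Now integrate over $\M$, which has volume $\ll Y^{O(1)}P^{-n\cD}$.
\end{proof}

We estimate $\Sigma$ and $\mathcal J$ by stationary phase, with exponents that depend only polynomially on $D$. Bounds for such local sums by means of singularity theory can be found in \cite{Ngu}; the argument below is direct.

We have $D2^D\ge3D(D-1)$, and $c(d,D)\ge8D(D-1)$ for $2\le d<D$. So \eqref{eq:hyp} gives $\sigma>6T\binom D2$, and we can fix $\kappa$ with
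\begin{equation}\label{eq:kappa}
T+1\le2T<\kappa<\frac{\sigma}{3\binom D2}.
\end{equation}
From now on, $v$ is a place of $K$ and $\|\cdot\|_v$ is its normalised absolute value, extended to vectors by the maximum. A ball $\{\|x\|_v\le r\}$ in $K_v$ has measure $O(r)$. For finite $v$, let $\mathcal U_v:=\OO_v^s$, with measure $1$. For infinite $v$, let $\mathcal U_v$ be a fixed large ball in $K_v^s$. Implied constants do not depend on $v$.

\begin{lemma}\label{lem:slice}
There is a finite set $\mathcal L\subset\mathrm{SL}_s(\ZZ)$ with the following property. For $d\in\Delta$ and $L\in\mathcal L$, let $R_L(c)$ be the resultant of the $\sigma$ partial derivatives of the form
\[
c\cdot F_d\bigl(L(x_1,\ldots,x_\sigma,0,\ldots,0)\bigr).
\]
Then $\max_L\|R_L(c)\|_v\gg1$ whenever $c\in K_v^{t_d}$ and $\|c\|_v=1$. For all but finitely many $v$, this maximum is always $1$.
\end{lemma}

\begin{proof}
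For nonzero $c\in\overline K^{t_d}$, the singular locus of $c\cdot F_d$ has affine dimension at most $s-\sigma$. By Bertini's theorem, the restriction of this form to a general subspace of dimension $\sigma$ is nonsingular. As $\mathrm{SL}_s(\ZZ)$ is Zariski dense in $\mathrm{SL}_s$, we get $R_L(c)\ne0$ for some $L\in\mathrm{SL}_s(\ZZ)$. Hence finitely many of the forms $R_L\in\OO[c]$ have no common nontrivial zero. By the Nullstellensatz, they generate an ideal of $K[c]$ that contains a power of each $c_i$. Both assertions follow.
\end{proof}

The determinant in the next proof is modelled on the behaviour of transfinite diameter under polynomial maps, for which see \cite{DR}.

\begin{lemma}\label{lem:sublevel}
Let $a\in K_v^T$ with $\|a\|_v=1$, let $\xi\in K_v^s$, and let $\eta>0$. Then the set
\[
\{\xx\in\mathcal U_v:\|\nabla(a\cdot G)(\xx)+\xi\|_v\le\eta\}
\]
has measure $O(\eta^{3\kappa})$. The same holds with $F$ in place of $G$.
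\end{lemma}

\begin{proof}
The last sentence is the special case $G=F$. We may assume that $\eta<1$. Let $A_d$ be the maximum of $\eta$ and the $\|a_e\|_v$ with $e\ge d$. Then $\prod_{d\in\Delta}A_{d+1}/A_d=\eta$. Since $\sum_{d\in\Delta}(d-1)\le\binom D2$, there is $d\in\Delta$ with
\[
\eta_1:=A_{d+1}/A_d\le\eta^{(d-1)/\binom D2}.
\]
In particular, $A_d=\|a_d\|_v$. Remove the terms $a_e\cdot G_e$ with $e>d$ from $a\cdot G+\xi\cdot\xx$, and divide by the largest coordinate of $a_d$. Then change variables by a suitable $L\in\mathcal L$, and fix the last $s-\sigma$ variables. We obtain a polynomial $g$ of degree $d$ in $\sigma$ variables. Its leading form $f$ has bounded coefficients, and the resultant of $\nabla f$ has absolute value $\gg1$. The corresponding slice $E$ of our set is bounded, and $\|\nabla g\|_v\ll\eta_1$ on $E$. By Fubini's theorem and \eqref{eq:kappa}, it suffices to show that the measure $\mu$ of $E$ satisfies
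\begin{equation}\label{eq:mu}
\mu\ll\eta_1^{\sigma/(d-1)-\epsilon}.
\end{equation}
Assume that $\mu>0$, and fix a large integer $N$. We shall bound a Vandermonde determinant from below and from above.

Sort the fibres of $E$ dyadically by their measure, one coordinate at a time, starting with the last. This gives sets $E_i\subset K_v^i$, with $E_\sigma=E$ and $E_0$ a point, and numbers $\ell_i>0$ with $\ell_1\cdots\ell_\sigma\gg\mu^{1+\epsilon}$. They have the property that the fibre of $E_i$ over each point of $E_{i-1}$ has measure at least $\ell_i$. Such a fibre contains $N+1$ points with mutual distances $\gg\ell_i$. So we can choose points
\[
\xx_{\mathbf m}=(u_{m_1},u_{m_1m_2},\ldots,u_{m_1\cdots m_\sigma})\in E\qquad(\mathbf m\in\ZZ_{\ge0}^\sigma,\ |\mathbf m|:=\textstyle\sum_im_i\le N)
\]
such that $\|u_{m_1\cdots m_{i-1}j}-u_{m_1\cdots m_{i-1}j'}\|_v\gg\ell_i$ for $j\ne j'$. We have
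\[
\mathcal V:=\det\bigl(\xx_{\mathbf m}^{\mathbf k}\bigr)_{|\mathbf m|,|\mathbf k|\le N}=\pm\prod_{\mathbf m}\prod_{i=1}^\sigma\prod_{j<m_i}\bigl(u_{m_1\cdots m_i}-u_{m_1\cdots m_{i-1}j}\bigr).
\]
To see this, pass to the basis consisting of the monomials free of $x_1$ and the products of $x_1-u_0$ with the monomials of degree less than $N$. The latter vanish at the points with $m_1=0$. So the matrix becomes block triangular, and the formula follows by induction on $\sigma+N$. If $Q$ is the number of indices $\mathbf m$, then $\sum_{\mathbf m}m_i=QN/(\sigma+1)$ for each $i$. Therefore
\begin{equation}\label{eq:lower}
\|\mathcal V\|_v\gg\mu^{(1+\epsilon)QN/(\sigma+1)}.
\end{equation}

For the upper bound, we use the elimination property of the resultant. There is $N_0=N_0(\sigma,d)$ such that every monomial of degree $N_0$ is a combination of the $\partial f/\partial x_i$, the multipliers being forms with bounded coefficients. By iteration, each monomial $\xx^{\mathbf k}$ is a homogeneous combination of the same kind of products of $l$ such derivatives, where $l\ge(|\mathbf k|-N_0)/(d-1)$. Replace $f$ by $g$ in this expression. We obtain a polynomial with leading form $\xx^{\mathbf k}$ whose values on $E$ are $O(\eta_1^l)$. These polynomials arise from the monomials by a unitriangular change of basis. Hence
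\[
\|\mathcal V\|_v\ll\eta_1^{(\sigma QN/(\sigma+1)-QN_0)/(d-1)} .
\]
Comparing this with \eqref{eq:lower} and taking $N$ large, we get \eqref{eq:mu}.
\end{proof}

\begin{lemma}\label{lem:series}
The series $\mathfrak S$ converges absolutely, and $\mathfrak S-\mathfrak S(P)\ll P^{-\delta}$ for some $\delta>0$.
\end{lemma}

\begin{proof}
Suppose first that $\gamma$ has annihilator $\ppp^k$ with $k\ge1$, and let $q:=\N\ppp$. Then $\Sigma(\gamma)$ is the mean of $\psi(a\cdot G(\xx))$ over $\xx\in\n_\ppp^s$. Here $\psi$ is a primitive additive character of $\OO/\ppp^k$, and $a\not\equiv0\bmod\ppp$. We claim that
\begin{equation}\label{eq:local}
\Sigma(\gamma)\ll q^{-k\kappa}.
\end{equation}
In proving this we may discard finitely many prime powers.

Let $k\ge2$. We may assume that $\ppp^{\lceil k/2\rceil}\subseteq\n_\ppp$. Average over the translations of $\xx$ by vectors with entries in $\ppp^{\lceil k/2\rceil}$. This shows that only those $\xx$ with $\nabla(a\cdot G)(\xx)\equiv0\bmod\ppp^{\lfloor k/2\rfloor}$ contribute. Since $3\lfloor k/2\rfloor\ge k$, Lemma \ref{lem:sublevel} gives \eqref{eq:local}.

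Let $k=1$, and let $d$ be maximal with $a_d\not\equiv0\bmod\ppp$. We may assume that $\ppp\nmid D!\,\n$. Change variables as in Lemma \ref{lem:slice}, and fix the last $s-\sigma$ of them. We are left with a character sum over $\mathbb F_q^\sigma$ of a polynomial whose degree $d$ is prime to $q$ and whose leading form is nonsingular. By Deligne's theorem \cite[Th\'eor\`eme 8.4]{Del}, such a sum has absolute value at most $(d-1)^\sigma q^{\sigma/2}$. Hence $\Sigma(\gamma)\ll q^{-\sigma/2}\le q^{-\kappa}$.

The Chinese remainder theorem and \eqref{eq:local} now give $\Sigma(\gamma)\ll\N\aaa^{\epsilon-\kappa}$ when $\gamma$ has annihilator $\aaa$. There are at most $\N\aaa^T$ such $\gamma$, and each has order at most $\N\aaa$. As $\kappa>T+1$, the lemma follows.
\end{proof}

\section{Major arcs: singular integral}\label{sec:integral}

It was pointed out in \cite{FM} that the singular integral needs an argument specific to number fields if the hypothesis is to be independent of $n$. We obtain decay at each infinite place separately.

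\begin{lemma}\label{lem:J}
For $\theta\in V^T$, we have
\[
\mathcal J(\theta)\ll(2+|\theta|)^\epsilon\prod_{v\mid\infty}(1+\|\theta\|_v)^{-\kappa}.
\]
\end{lemma}

\begin{proof}
Choose smooth functions $\omega_v$ supported in $\mathcal U_v$ whose product is $1$ on $\cB$. Let $\chi$ be the convolution of $\mathbf 1_\cB$ with a smooth approximate identity of width $\tau:=(2+|\theta|)^{-n\kappa}$. Replacing $\mathbf 1_\cB$ by $\chi\prod_v\omega_v$ changes $\mathcal J(\theta)$ by $O(\tau)$, which is acceptable. Since $\cB$ is a box, $\|\widehat\chi\|_1\ll(\log(2/\tau))^{ns}$. By Fourier inversion, it therefore suffices to show that
\[
\int_{K_v^s}\omega_v(\xx)\exp(2\pi if(\xx))\dd\xx\ll(1+\|\theta\|_v)^{-\kappa},\qquad f(\xx):=\Tr_{K_v/\RR}(\theta\cdot F(\xx)+\xi\cdot\xx),
\]
uniformly in $\theta\in K_v^T$ and $\xi\in K_v^s$.

Let $R$ be the Euclidean length of $\theta$. We may assume that $R\ge1$. All derivatives of $f$ of order at least $2$ are $O(R)$ on $\mathcal U_v$. Cut the integral by a smooth partition of unity at the scale $R^{-1/2}$. On the piece with centre $\xx_0$, substitute $\xx=\xx_0+R^{-1/2}\yy$. The phase becomes $f(\xx_0)+R^{-1/2}\nabla f(\xx_0)\cdot\yy$ plus a function with bounded derivatives.

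If $|\nabla f(\xx_0)|\ge R^{2/3}$, repeated integration by parts shows that the piece contributes $O_A(R^{-A})$ for every $A$. On all other pieces we have $|\nabla f|\ll R^{2/3}$. Divide by the largest coordinate of $\theta$, and apply Lemma \ref{lem:sublevel} with $\eta\asymp\|\theta\|_v^{-1/3}$. This shows that the union of these pieces has measure $O(\|\theta\|_v^{-\kappa})$.
\end{proof}

\begin{lemma}\label{lem:integral}
The integral $\mathfrak J$ converges absolutely, and $\mathfrak J-\mathfrak J(P)\ll P^{-\delta}$ for some $\delta>0$.
\end{lemma}

\begin{proof}
We have $2+|\theta|\ll\prod_{v\mid\infty}(1+\|\theta\|_v)$. By Lemma \ref{lem:J},
\[
(2+|\theta|)^{1/2}\,|\mathcal J(\theta)|\ll\prod_{v\mid\infty}(1+\|\theta\|_v)^{1-\kappa}.
\]
The right-hand side is integrable over $V^T=\prod_{v\mid\infty}K_v^T$, because $\kappa-1>T$. Both assertions follow.
\end{proof}

To prove Theorem \ref{thm:main}, choose $\varpi_{\min\Delta}$ as in Lemma \ref{lem:major} and the remaining $\varpi_d$ as in Lemma \ref{lem:minor2}. These two lemmas give the asymptotic formula with the leading factor $\mathfrak S(P)\mathfrak J(P)$. By Lemmas \ref{lem:series} and \ref{lem:integral}, this factor may be replaced by $\mathfrak S\mathfrak J$.

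\end{document}
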